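\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}

\begin{document}
\title[Density and One-Sided Curvature Bounds]{Density Properties of Sets under One-Sided Curvature Bounds and in Heisenberg Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that sets of Hausdorff density one have integer dimension and are rectifiable in spaces with curvature bounded above or below, in $\mathrm{RCD}(K,N)$ spaces, in uniformly convex Banach spaces and in Ptolemaic spaces. We obtain the same result for a large class of homogeneous groups, which includes the first Heisenberg group with an arbitrary homogeneous distance.
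\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be a measurable subset of a metric space $X$, and suppose that $0<\Hm^\alpha(E)<\infty$ for some $\alpha>0$. We call $E$ \emph{$\alpha$-regular} if
\begin{align*}
\Theta^\alpha(E,x):=\lim_{r\to0^+}\frac{\Hm^\alpha(E\cap B(x,r))}{(2r)^\alpha}=1
\end{align*}
for $\Hm^\alpha$-almost every $x\in E$. When $X=\R^d$ and $\alpha=d$, Lebesgue's theorem says that every such set is regular. For $\alpha<d$, regularity is a strong restriction. By the work of Besicovitch \cite{Bes}, Marstrand \cite{Mar61,Mar64} and Mattila \cite{Mat75}, a subset of $\R^d$ is $\alpha$-regular exactly when $\alpha$ is an integer and the set is $\alpha$-rectifiable. Preiss \cite{Pre} later showed that, in $\R^d$, it is enough for the density to exist and be positive and finite.

Kirchheim \cite{Kir} proved that rectifiable sets are regular in every metric space. The converse is a longstanding conjecture (see \cite{JM,Mat23}), and Preiss and Ti\v{s}er \cite{PT} proved it for $\alpha=1$. For larger $\alpha$, the positive results we know of all require special coordinates on $X$. Chleb\'ik obtained a Euclidean version with constants independent of $d$ (see \cite[Chapter 17]{Mat95}). Wilson \cite{Wil} treated finite-dimensional Banach spaces with strictly convex norms. Julia and Merlo \cite{JM} treated homogeneous groups with smooth-box norms.

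In this article we settle the conjecture for the standard classes of spaces with curvature bounds.

\begin{theorem}\label{main}
Let $X$ be a complete metric space of one of the following types:
\begin{enumerate}
\item[(i)] a space with curvature bounded above, or bounded below, in the sense of Alexandrov;
\item[(ii)] an $\mathrm{RCD}(K,N)$ space with $N<\infty$;
\item[(iii)] a uniformly convex geodesic space, for instance a uniformly convex Banach space;
\item[(iv)] a Ptolemaic space.
\end{enumerate}
Let $\alpha>0$, and let $E\subset X$ be $\Hm^\alpha$-measurable with $0<\Hm^\alpha(E)<\infty$. Then $E$ is $\alpha$-regular if and only if $\alpha$ is an integer and $E$ is $\alpha$-rectifiable.
\end{theorem}

In (i), (iii) and (iv), $X$ need not be locally compact. The theorem thus covers every complete $\mathrm{CAT}(0)$ space, every $L^p$ with $1<p<\infty$, and the quadratic Wasserstein space over $\R^d$. In (ii), the set $E$ may lie in the singular part of $X$. So the statement does not follow from the rectifiability of the ambient space, a separate question that is studied under weaker Ricci bounds in \cite{MMR,Li}.

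Our second theorem concerns a homogeneous group $G$ with first layer $V_1$. A homogeneous distance on $G$ induces a quotient norm on $V_1$, which we call the \emph{horizontal norm}. The definitions are recalled in Section \ref{prelim}.

\begin{theorem}\label{groups}
Let $d$ be a homogeneous distance on a homogeneous group $G$, and assume one of the following:
\begin{enumerate}
\item[(a)] $G$ is a Heisenberg group, or more generally a M\'etivier group, and $d$ is arbitrary;
\item[(b)] $G$ is arbitrary, and $d(e,\cdot)$ is locally Lipschitz on $G\setminus\{e\}$ in exponential coordinates;
\item[(c)] $G$ is a Carnot group of step two, and $d$ is the Carnot--Carath\'eodory distance of a strictly convex norm.
\end{enumerate}
Then:
\begin{enumerate}
\item If the horizontal norm is strictly convex, or if $\dim V_1\le2$, the conclusion of Theorem \ref{main} holds in $(G,d)$.
\item If $G\neq V_1$, some compact set $S\subset G$ has larger Haar measure than a ball of radius $\frac12\operatorname{diam}S$.
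\end{enumerate}
\end{theorem}

In particular, the conjecture holds in the first Heisenberg group for every homogeneous distance, and in all Heisenberg groups for every rotation invariant one. Case (b) contains the box norms of \cite{JM} and the smooth norms of \cite{HS}, in any step. Part (2) is the failure of the sharp isodiametric inequality. This was shown for particular distances in \cite{Rig,JM}. To our knowledge it was not known for arbitrary distances even in the first Heisenberg group.

Our starting point is Wilson's treatment \cite{Wil} of Marstrand's reflection argument. For two nearby points $a,b$ of a regular set, a comparison of diameters produces a third point far from $a$. Uniform convexity then places this point near $2b-a$, and a set closed under such reflections is flat. The first step works in any metric space (Lemma \ref{reflect}). The difficulty is that $2b-a$ has no meaning in our setting. We give it one by replacing each point with its distance function. All balls of a given radius in a tangent have the same mass, so the second difference of the distance functions along a reflected triple has mean zero at infinity. A curvature bound of either sign forces this second difference to vanish at infinity (Lemma \ref{symmetry}). The reflections then become linear, and Wilson's strategy applies. We learned the use of radial integrals against uniform measures from \cite{Pre}. Distances to far points are familiar coordinates in Alexandrov geometry, and the passage from flat tangents to rectifiability is Bate's theorem \cite{Bat}.

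Section \ref{prelim} collects definitions and the results we quote. Section \ref{s:main} shows that a tangent with a one-sided curvature bound is flat. Section \ref{s:proj} contains the projection lemmas needed for $\mathrm{RCD}$ spaces and for groups, and Section \ref{s:concl} completes the proofs.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}\label{prelim}

Balls are closed, and $|S|$ is the diameter of $S$. We normalize Hausdorff measure by
\begin{align*}
\Hm^\alpha(E)=\sup_{\delta>0}\ \inf\Big\{\sum_i|U_i|^\alpha~:~E\subset\bigcup_iU_i,\ |U_i|\le\delta\Big\}.
\end{align*}
A set is \emph{$m$-rectifiable} if countably many Lipschitz images of subsets of $\R^m$ cover $\Hm^m$-almost all of it.

\begin{theorem}[\cite{Kir,PT}]\label{KPT}
In any metric space, a measurable $m$-rectifiable set with $0<\Hm^m(E)<\infty$ is $m$-regular, and a $1$-regular set is $1$-rectifiable.
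\end{theorem}

Let $\nu$ be the restriction of $\Hm^\alpha$ to $E$. A \emph{tangent} of $E$ at $x$ is a limit of the pointed spaces $(\overline E,d/r_j,r_j^{-\alpha}\nu,x)$ with $r_j\to0$. As in \cite{Bat}, this means that after isometric embeddings into a common space, the base points converge and the measures converge weakly. We identify a tangent with its support. At a point of density one, our normalization differs from that of \cite{Bat} by a constant factor.

\begin{theorem}[Bate \cite{Bat}]\label{bate}
Let $X$ be complete, let $m$ be a positive integer, and let $E\subset X$ be measurable with $\Hm^m(E)<\infty$. Suppose that at $\Hm^m$-almost every $x\in E$ the lower $m$-density is positive, and there is $K_x$ such that every tangent of $E$ at $x$ is $K_x$-bi-Lipschitz equivalent to $\R^m$. Then $E$ is $m$-rectifiable.
\end{theorem}

The next definition is the exact form of the almost uniform sets of \cite{Mat75,Wil}.

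\begin{definition}
An \emph{$\alpha$-model} is a nonempty proper metric space $\Sigma$ with a Borel measure $\mu$ such that
\begin{enumerate}
\item[(M1)] $\mu(B(a,r))=(2r)^\alpha$ for all $a\in\Sigma$ and $r>0$;
\item[(M2)] $\mu(S)\le|S|^\alpha$ for all Borel sets $S\subset\Sigma$.
\end{enumerate}
\end{definition}

By (M1), an $s$-separated subset of a ball of radius $\rho$ has at most $(1+3\rho/s)^\alpha$ points. Together with (M2), this shows that every ball of $\Sigma$ has Hausdorff dimension $\alpha$. Also $\alpha\ge1$, because (M1) and properness imply that the Lipschitz function $d(a,\cdot)$ maps $\Sigma$ onto $[0,\infty)$.

\begin{lemma}\label{tangent}
Let $E$ be $\alpha$-regular. At almost every $x\in E$, tangents exist and every tangent is an $\alpha$-model. Moreover, every tangent is a pointed Gromov--Hausdorff limit of subsets of $(X,d/r_j,x)$.
\end{lemma}

\begin{proof}
We use the density theorems \cite[2.10.18--19]{Fed} and Egorov's theorem. Up to a null set, $E$ is a countable union of sets $E_0$, each with a function $\omega(r)\to0$ as $r\to0$ such that
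\begin{align*}
\nu(B(a,r))&\ge(1-\omega(r))(2r)^\alpha &&\text{for }a\in E_0,\\
\nu(S)&\le(1+\omega(r))|S|^\alpha &&\text{if }S\cap E_0\ne\emptyset\text{ and }|S|\le r.
\end{align*}
Almost every $x\in E_0$ satisfies $\nu(B(x,r)\setminus E_0)=o(r^\alpha)$. Fix such a point. For fixed $s,T>0$,
\begin{align*}
r^{-\alpha}\nu(E_0\cap B(a,sr))\to(2s)^\alpha\qquad\text{as }r\to0,
\end{align*}
uniformly for $a\in E_0\cap B(x,Tr)$. This bounds the size of separated sets, so Gromov's compactness theorem applies. Every sequence $r_j\to0$ therefore has a subsequence along which $(E_0,d/r_j,r_j^{-\alpha}\nu,x)$ converges in the pointed measured Gromov--Hausdorff sense to a proper space $(\Sigma,\mu)$. Lower semicontinuity of mass on open sets gives (M2). Upper semicontinuity on closed balls gives $\mu(B(a,s))\ge(2s)^\alpha$, and (M1) follows. The part of $\nu$ outside $E_0$ vanishes in the limit, so every tangent arises in this way.
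\end{proof}

We now describe the ambient spaces.

\begin{definition}
A metric space is \emph{Ptolemaic} if
\begin{align*}
d(a,c)\,d(b,x)\le d(a,b)\,d(c,x)+d(b,c)\,d(a,x)\qquad\text{for all }a,b,c,x.
\end{align*}
A geodesic space is \emph{uniformly convex} if each function $d(\cdot,x)$ is convex along geodesics and, for every $\varepsilon>0$, there is $\delta>0$ with the following property: if $y,z\in B(p,r)$ and $d(y,z)\ge\varepsilon r$, then every midpoint of $y$ and $z$ lies in $B(p,(1-\delta)r)$.
\end{definition}

We use the following facts about curvature bounds.
\begin{enumerate}
\item[(F1)] If $X$ has curvature bounded above, the ultralimits of $(X,d/r_j,x)$ are $\mathrm{CAT}(0)$ spaces \cite{BH}. In such a space each $d(\cdot,x)$ is convex along geodesics.
\item[(F2)] If $X$ has curvature bounded below, then in these ultralimits the three Euclidean comparison angles at $b$ of any quadruple $(b;a,c,x)$ have sum at most $2\pi$ \cite{AKP}.
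\item[(F3)] If $X$ is an $\mathrm{RCD}(K,N)$ space, the spaces $(X,d/r_j,x)$ subconverge to a proper geodesic $\mathrm{RCD}(0,N)$ space $Z$ \cite{GMS}. Repeated use of Gigli's splitting theorem \cite{Gig} gives an isometry $Z=\R^k\times Z'$, where $Z'$ contains no line.
\end{enumerate}
Here a \emph{line} is an isometric image of $\R$.

\begin{definition}
A \emph{homogeneous group} is a simply connected Lie group $G$ whose Lie algebra has a grading $\bigoplus_{s\ge1}V_s$. We identify $G$ with its Lie algebra, and let $\delta_\lambda$ act on $V_s$ by $\lambda^s$. A \emph{homogeneous distance} is a continuous, proper, left-invariant distance with $d(\delta_\lambda p,\delta_\lambda q)=\lambda d(p,q)$. We write $N(p)=d(e,p)$. The projection $\pi:G\to V_1$ is a homomorphism, and the \emph{horizontal norm} is
\begin{align*}
\|v\|:=\min\{N(p)~:~\pi p=v\}.
\end{align*}
The group is \emph{M\'etivier} if it equals $V_1\oplus V_2$ with $V_1\ne0$, and $[V_1,v]=V_2$ for every nonzero $v\in V_1$.
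\end{definition}

The Heisenberg groups are the M\'etivier groups with $\dim V_2=1$.

\begin{theorem}[Hakavuori \cite{Hak}]\label{hak}
In a step two Carnot group with the Carnot--Carath\'eodory distance of a strictly convex norm, every line is a left translate of a horizontal one-parameter subgroup.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Main Arguments}\label{s:main}

Throughout this section, $(\Sigma,\mu)$ is an $\alpha$-model.

\subsection{Reflections and Geometry}

\begin{definition}
We say that $c$ is a \emph{reflection of $a$ through $b$}, and that $(a,b,c)$ is a \emph{reflected triple of step $r>0$}, if
\begin{align*}
d(a,b)=d(b,c)=r\qquad\text{and}\qquad d(a,c)=2r.
\end{align*}
\end{definition}

The first lemma is the metric part of the argument of Marstrand \cite{Mar61} and Wilson \cite{Wil}.

\begin{lemma}\label{reflect}
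For any distinct $a,b\in\Sigma$, there is a reflection of $a$ through $b$ in $\Sigma$.
\end{lemma}

\begin{proof}
Let $r=d(a,b)$. A point $c\in B(b,r)$ with $d(a,c)\ge2r$ is a reflection, by the triangle inequality. If there is no such point, compactness gives $t\in(0,r/4)$ with $d(a,\cdot)\le2r-3t$ on $B(b,r)$. Set
\begin{align*}
S=B(b,r-t)\cup B(a,t/2).
\end{align*}
The two balls are disjoint, and $|S|\le2(r-t)$. By (M1), $\mu(S)=(2(r-t))^\alpha+t^\alpha$. This contradicts (M2).
\end{proof}

We iterate the lemma in two ways. Given $a,b$ at distance $r>0$, put $c_0=b$ and let $c_{k+1}$ be a reflection of $a$ through $c_k$. With $r_k=2^kr$, we have $d(a,c_k)=d(c_k,c_{k+1})=r_k$. The triangle inequality then gives
\begin{align}\label{ray}
d(c_j,c_k)=r_k-r_j\qquad\text{for }j\le k.
\end{align}
We call $(c_k)$ a \emph{doubling sequence} for $(a,b)$.

\begin{lemma}\label{line}
If $\Sigma$ is contained isometrically in a geodesic space $Z$, then any two points of $\Sigma$ lie on a line in $Z$.
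\end{lemma}

\begin{proof}
Call the two points $a_0$ and $b_0$. Let $b_{k+1}$ be a reflection of $a_k$ through $b_k$, and let $a_{k+1}$ be a reflection of $b_{k+1}$ through $a_k$. By induction, the consecutive distances in the chain $a_k,\dots,a_0,b_0,\dots,b_k$ add up to $d(a_k,b_k)$. Both ends of the chain tend to infinity. Joining consecutive points by geodesics of $Z$ therefore gives a line.
\end{proof}

\subsection{Approximation by Distance Functions}

The following weak condition is all that we retain from a curvature bound.

\begin{definition}
Let $\sigma\in\{+1,-1\}$ and $A\ge0$. A metric space satisfies $C(\sigma,A)$ if, for every reflected triple $(a,b,c)$ of step $r$ and every $x\ne b$,
\begin{align*}
\sigma\big[d(a,x)+d(c,x)-2d(b,x)\big]\ge-\frac{Ar^2}{d(b,x)}.
\end{align*}
\end{definition}

A normed space satisfies $C(+1,0)$ if it is strictly convex, since then $c=2b-a$. Our goal in this section is the following statement.

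\begin{proposition}\label{flat}
If an $\alpha$-model $\Sigma$ satisfies $C(\sigma,A)$, then $\alpha$ is an integer and $\Sigma$ is $K$-bi-Lipschitz equivalent to $\R^\alpha$, where $K$ depends only on $\alpha$ and $A$.
\end{proposition}

Assume from now on that $\Sigma$ satisfies $C(\sigma,A)$, and fix $o\in\Sigma$. By (M1), for every $a\in\Sigma$ and $R>0$,
\begin{align}\label{mass}
\int e^{-d(a,x)/R}\,d\mu(x)=\Gamma(\alpha+1)(2R)^\alpha=:Z_R.
\end{align}
Define probability measures $P_R$ and bounded functions $u_a$ on $\Sigma$ by
\begin{align*}
dP_R(x)=Z_R^{-1}e^{-d(o,x)/R}\,d\mu(x),\qquad u_a(x)=d(a,x)-d(o,x).
\end{align*}
On the linear span of the $u_a$, consider the seminorm
\begin{align*}
\|f\|_W:=\limsup_{R\to\infty}\int|f|\,dP_R.
\end{align*}
Let $W$ be the quotient normed space, and let $\Phi(a)\in W$ be the class of $u_a$. Then $\Phi(o)=0$. The map $\Phi$ is $1$-Lipschitz because $|u_a-u_b|\le d(a,b)$.

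The main point is that $\Phi$ turns metric reflections into linear ones.

\begin{lemma}\label{symmetry}
If $(a,b,c)$ is a reflected triple in $\Sigma$, then $\Phi(c)=2\Phi(b)-\Phi(a)$.
\end{lemma}

\begin{proof}
For any $p\in\Sigma$, \eqref{mass} says that $\int e^{-u_p/R}\,dP_R=1$. We have $|u_p|\le d(o,p)$, and $|e^{-t}-1+t|\le t^2$ for $|t|\le1$. Hence
\begin{align*}
\Big|\int u_p\,dP_R\Big|\le\frac{d(o,p)^2}{R}\qquad\text{for }R\ge d(o,p).
\end{align*}
So the function $D=\sigma(u_a+u_c-2u_b)$ satisfies $\int D\,dP_R\to0$.

Let $r$ be the step of the triple. By the triangle inequality and $C(\sigma,A)$, the negative part of $D$ satisfies
\begin{align*}
D^-(x)\le\min\{2r,\ Ar^2/d(b,x)\}.
\end{align*}
Since $P_R(B(b,T))\le(2T)^\alpha/Z_R\to0$ for each fixed $T$, it follows that $\int D^-\,dP_R\to0$. Finally, $|D|=D+2D^-$, so $\|D\|_W=0$.
\end{proof}

We must also show that $\Phi$ does not collapse distances. For this we use the reflections at all larger scales.

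\begin{lemma}\label{separate}
There is $c_*=c_*(\alpha,A)>0$ such that $\|\Phi(a)-\Phi(b)\|_W\ge c_*\,d(a,b)$ for all $a,b\in\Sigma$.
\end{lemma}

\begin{proof}
Choose an integer $L\ge1$ with $2^{-L}A\le1/8$, and put $\eta=2^{-L-3}$. Let $r=d(a,b)>0$, and let $(c_k)$ be a doubling sequence for $(a,b)$. Fix $n>L$ so large that $R:=r_n\ge d(o,a)$.

If $\sigma=+1$, let $y=c_n$. If $\sigma=-1$, let $y$ be a reflection of $c_n$ through $a$. In both cases \eqref{ray} and the triangle inequality give
\begin{align}\label{far}
d(a,y)=R,\qquad d(c_k,y)=R-\sigma r_k\quad\text{for }k\le n.
\end{align}
Define the slopes
\begin{align*}
s_k(x)=\frac{d(c_k,x)-d(a,x)}{r_k}.
\end{align*}
Since $r_{k+1}=2r_k$,
\begin{align*}
d(a,x)+d(c_{k+1},x)-2d(c_k,x)=r_{k+1}\big(s_{k+1}(x)-s_k(x)\big).
\end{align*}

Let $x\in B(y,\eta R)$ and $k<n$. By \eqref{far}, $d(c_k,x)\ge R/4$. Applying $C(\sigma,A)$ to the triple $(a,c_k,c_{k+1})$, we obtain
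\begin{align*}
\sigma s_k(x)\le\sigma s_{k+1}(x)+\frac{2Ar_k}{R}.
\end{align*}
We sum over $0\le k<n-L$ and use $\sum_{k<n-L}r_k\le2^{-L}R$. This gives
\begin{align*}
\sigma s_0(x)\le\sigma s_{n-L}(x)+\tfrac14.
\end{align*}
By \eqref{far}, $\sigma s_{n-L}(y)=-1$. The function $s_{n-L}$ is $(2^{L+1}/R)$-Lipschitz, so $\sigma s_{n-L}(x)\le-\frac34$. Thus $\sigma s_0(x)\le-\frac12$, and therefore
\begin{align*}
|u_a-u_b|\ge r/2\qquad\text{on }B(y,\eta R).
\end{align*}

On this ball $d(o,\cdot)\le3R$. By (M1), its $P_R$-measure is at least $e^{-3}\eta^\alpha/\Gamma(\alpha+1)$. Letting $n\to\infty$ proves the lemma with $c_*=e^{-3}\eta^\alpha/(2\Gamma(\alpha+1))$.
\end{proof}

\subsection{Passing to the Linear Case}

We now have a bi-Lipschitz copy of $\Sigma$ in a normed space, and this copy is closed under the operation $(a,b)\mapsto2b-a$. In \cite{Mar61,Mat75,Wil}, flatness is obtained from an approximate version of this property by iteration. Here the symmetry is exact, and the standard argument for closed subgroups suffices.

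\begin{proof}[Proof of Proposition \ref{flat}]
Let $Y=\Phi(\Sigma)$. By Lemma \ref{separate}, $Y$ is bi-Lipschitz equivalent to $\Sigma$. It is therefore proper and closed in $W$. By Lemmas \ref{reflect} and \ref{symmetry}, $2y'-y\in Y$ whenever $y,y'\in Y$. Since $0\in Y$, we get $-Y=Y$ and $y+2y'\in Y$ for all $y,y'\in Y$. Let $\Lambda$ be the closure of the additive group generated by $2Y=\{2y:y\in Y\}$. Then
\begin{align}\label{sandwich}
2Y\subset\Lambda\subset Y.
\end{align}
Let $V$ be the largest linear subspace contained in $\Lambda$. It is finite-dimensional because $Y$ is proper.

We claim that $\Lambda\setminus V$ has positive distance from $V$. Suppose not. After subtracting nearest points of $V$, we find $\gamma_j\in\Lambda$ with
\begin{align*}
0<\varepsilon_j:=\|\gamma_j\|_W=\operatorname{dist}(\gamma_j,V)\to0.
\end{align*}
By properness, a subsequence of $\lfloor1/\varepsilon_j\rfloor\gamma_j$ converges to some $v$, and $\operatorname{dist}(v,V)=1$. Along this subsequence, $\lfloor t/\varepsilon_j\rfloor\gamma_j\to tv$ for every $t\in\R$. Hence $V+\R v\subset\Lambda$, contrary to the choice of $V$.

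By the claim and \eqref{sandwich}, $Y$ coincides with $V$ near $0$. Comparing Hausdorff dimensions gives $\alpha=\dim V$.

Suppose next that $\gamma\in\Lambda\setminus V$. Then $V+\mathbb{Z}\gamma\subset Y$ contains a lattice of rank $\alpha+1$, which has at least $c\rho^{\alpha+1}$ points in a ball of large radius $\rho$. This contradicts the bound on separated subsets of $\Sigma$. So $\Lambda=V$, and \eqref{sandwich} gives $Y=V$. By John's theorem, $V$ is $\sqrt\alpha$-isomorphic to $\R^\alpha$, which completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Projections}\label{s:proj}

An $\mathrm{RCD}$ space or a homogeneous group need not satisfy $C(\sigma,A)$ itself. However, a model inside such a space is very restricted, because each pair of its points can be continued indefinitely. We show that a natural projection is isometric on it.

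\begin{lemma}\label{split}
Let $Z=\R^k\times Z'$ be a geodesic space, where $Z'$ contains no line. If $\Sigma\subset Z$ is an $\alpha$-model, then the projection to $\R^k$ is isometric on $\Sigma$.
\end{lemma}

\begin{proof}
By Lemma \ref{line}, any two points of $\Sigma$ lie on a line in $Z$. A line in a product projects in each factor to a line, traversed at constant speed, or to a point. So the two points have the same $Z'$-coordinate.
\end{proof}

In the next lemma, the M\'etivier case uses a long horizontal displacement to absorb a vertical error. This device is common in the study of geodesics in Carnot groups; see \cite{Hak,HL}.

\begin{lemma}\label{horizontal}
Let $(G,d)$ satisfy (a), (b) or (c) of Theorem \ref{groups}, and let $\Sigma\subset G$ be an $\alpha$-model. Then
\begin{align*}
d(a,b)=\|\pi a-\pi b\|\qquad\text{for all }a,b\in\Sigma.
\end{align*}
\end{lemma}

\begin{proof}
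Case (c) follows from Lemma \ref{line} and Theorem \ref{hak}.

In the other two cases, let $r=d(a,b)>0$, and let $(c_k)$ be a doubling sequence for $(a,b)$. Put $p=a^{-1}b$ and $w_k=b^{-1}c_k$. By \eqref{ray},
\begin{align*}
N(pw_k)=N(p)+N(w_k),\qquad N(w_k)\to\infty.
\end{align*}
It suffices to prove that
\begin{align}\label{absorb}
\liminf_{k\to\infty}\big[N(hw_k)-N(w_k)\big]\le0\qquad\text{for every }h\in\ker\pi.
\end{align}
Indeed, suppose that $\pi q=\pi p$, and put $h=q^{-1}p$. Then
\begin{align*}
N(p)+N(w_k)=N(qhw_k)\le N(q)+N(hw_k).
\end{align*}
So \eqref{absorb} gives $N(p)\le N(q)$. Hence $N(p)=\|\pi p\|$, as required.

\emph{Case (b).} We may assume that $\ker\pi$ is nontrivial. Let $s_0>1$ be the least weight occurring in it. Put $R=N(w_k)$ and $\hat w=\delta_{1/R}w_k$. The Euclidean size of $\delta_{1/R}h$ is $O(R^{-s_0})$. The group law is smooth, and $N$ is Lipschitz near the compact set $\{N=1\}$. Therefore
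\begin{align*}
N(hw_k)-N(w_k)=R\big[N((\delta_{1/R}h)\,\hat w)-N(\hat w)\big]=O(R^{1-s_0})\to0.
\end{align*}

\emph{Case (a).} We first show that $\pi w_k$ is unbounded. Suppose it is bounded. Then the steps $g_k=c_k^{-1}c_{k+1}$ also have bounded projections. Let $l=\dim V_2$. Along a subsequence, the elements $\delta_{1/r_k}g_{k+i}$ converge to elements $z_i\in V_2$, for $0\le i\le l$. By \eqref{ray},
\begin{align*}
N(z_i)=2^i,\qquad N\Big(\sum_iz_i\Big)=\sum_iN(z_i).
\end{align*}
These $l+1$ vectors satisfy a nontrivial relation $\sum_i\lambda_iz_i=0$. On $V_2$ we have $N(sz)=\sqrt s\,N(z)$ for $s>0$. So for small $|t|$,
\begin{align*}
\sum_iN(z_i)=N\Big(\sum_i(1+t\lambda_i)z_i\Big)\le\sum_i\sqrt{1+t\lambda_i}\;N(z_i).
\end{align*}
The right side is strictly concave in $t$, yet it has a minimum at $t=0$. This is a contradiction.

We may thus pass to a subsequence with $\|\pi w_k\|\to\infty$. By the M\'etivier condition and compactness of the unit sphere of $V_1$, there are $v_k\in V_1$ with
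\begin{align*}
[v_k,\pi w_k]=h,\qquad\|v_k\|\le C_h/\|\pi w_k\|.
\end{align*}
In a group of step two this means that $hw_k=v_kw_kv_k^{-1}$. Hence $N(hw_k)\le N(w_k)+2N(v_k)$. Since $N(v_k)\to0$, we obtain \eqref{absorb}.
\end{proof}

When the target of the projection is a plane, we can dispense with strict convexity.

\begin{lemma}\label{plane}
Let $\|\cdot\|$ be any norm on $\R^2$, and let $\Sigma\subset(\R^2,\|\cdot\|)$ be an $\alpha$-model with $\alpha>1$. Then $\Sigma=\R^2$ and $\alpha=2$.
\end{lemma}

\begin{proof}
Suppose that $\Sigma\ne\R^2$. Choose an open Euclidean disc that misses $\Sigma$ and whose boundary meets $\Sigma$, and blow up at a point of contact. As in Lemma \ref{tangent}, a limit of these blow-ups is an $\alpha$-model. We may therefore assume that $0\in\Sigma\subset\{x_2\ge0\}$. Since $\alpha>1$, (M2) implies that every line is $\mu$-null.

Let $v$ be a unit vector on the axis $\{x_2=0\}$. Let $[v,p]$ and $[-v,q]$ be the maximal segments of the unit sphere that start at $v$ and $-v$ and lie in the closed upper half-plane. They may be degenerate. Let $T^+$ and $T^-$ be the cones over these segments. The interiors of the two cones are disjoint, and on $T^\pm$ the norm agrees with a linear functional $\xi^\pm$ of norm one.

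Take $b\in\Sigma$ with $b_2>0$, and let $c\in\Sigma$ be a reflection of $b$ through $0$. Then $\|c\|=\|b\|$ and $\|b-c\|=2\|b\|$. So the segment $[b,-c]$ lies on the sphere of radius $\|b\|$. It meets the axis because $-c_2\le0$, and hence $b\in T^+\cup T^-$. Thus $\mu$ is concentrated on the interiors of $T^+$ and $T^-$.

For $z\in\R^2$, put
\begin{align*}
F(z)=\int e^{-\|x-z\|}\,d\mu(x)=\int_0^\infty e^{-t}\mu(B(z,t))\,dt,\qquad m^\pm=\int_{T^\pm}e^{-\|x\|}\,d\mu(x).
\end{align*}
By (M1) and (M2), $F$ has a maximum at $0$. By dominated convergence, $F$ is differentiable there, with derivative $m^+\xi^++m^-\xi^-$. This derivative vanishes, so
\begin{align}\label{half}
m^+=m^-=\tfrac12F(0),\qquad\xi^-=-\xi^+.
\end{align}
In particular, both segments are nondegenerate, and $-q,v,p$ lie in this order on the line $\{\xi^+=1\}$. Therefore
\begin{align*}
\|p-v\|+\|v+q\|=\|p+q\|\le2.
\end{align*}
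One of the two terms on the left is at most $1$, say the first. Then the triangle $T^+\cap B(0,t)$ has diameter $t$, and (M2) gives
\begin{align*}
\mu(T^+\cap B(0,t))\le t^\alpha=2^{-\alpha}\mu(B(0,t))\qquad\text{for all }t>0.
\end{align*}
Hence $m^+\le2^{-\alpha}F(0)$. Since $\alpha>1$, this contradicts \eqref{half}. So $\Sigma=\R^2$, and comparing dimensions gives $\alpha=2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Conclusion}\label{s:concl}

Lemma \ref{tangent}, Proposition \ref{flat} and Theorem \ref{bate} together give a criterion that is valid in every complete metric space.

\begin{theorem}\label{criterion}
Let $E$ be an $\alpha$-regular subset of a complete metric space. Suppose that for almost every $x\in E$ there is $A_x$ such that each tangent of $E$ at $x$ satisfies $C(+1,A_x)$ or $C(-1,A_x)$. Then $\alpha$ is an integer and $E$ is $\alpha$-rectifiable.
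\end{theorem}

It remains to check the hypothesis in each setting.

\begin{proof}[Proof of Theorem \ref{main}]
Rectifiable sets are regular by Theorem \ref{KPT}. Conversely, let $E$ be $\alpha$-regular, and let $\Sigma$ be a tangent as in Lemma \ref{tangent}. It embeds isometrically in an ultralimit of rescalings of $X$. Let $(a,b,c)$ be a reflected triple of step $r$ in $\Sigma$, and let $x\in\Sigma\setminus\{b\}$.

(i) Suppose that the curvature is bounded above. Then $b$ is the midpoint of a geodesic from $a$ to $c$ in a $\mathrm{CAT}(0)$ space, and (F1) gives $C(+1,0)$.

Suppose that the curvature is bounded below. The comparison angle at $b$ between $a$ and $c$ is $\pi$. By (F2), the other two angles have sum at most $\pi$, so their cosines have nonnegative sum. This means that
\begin{align*}
d(a,x)^2+d(c,x)^2\le2d(b,x)^2+2r^2.
\end{align*}
Consequently
\begin{align*}
d(a,x)+d(c,x)\le2\sqrt{d(b,x)^2+r^2}\le2d(b,x)+\frac{r^2}{d(b,x)},
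\end{align*}
which is $C(-1,1)$.

(ii) By (F3) and Lemma \ref{split}, $\Sigma$ is isometric to a subset of a Euclidean space. So it satisfies $C(+1,0)$.

(iii) Choose points $a_j,b_j,c_j,x_j$ in the rescalings of $X$ that converge to $a,b,c,x$. Let $m_j$ be a midpoint of $a_j$ and $c_j$. Both $b_j$ and $m_j$ lie within $r+o(1)$ of $a_j$ and of $c_j$. Suppose that $d(b_j,m_j)$ stays bounded below along a subsequence. By uniform convexity, a midpoint of $b_j$ and $m_j$ then lies within $(1-\delta)(r+o(1))$ of both $a_j$ and $c_j$, for some fixed $\delta>0$. This contradicts $d(a_j,c_j)\to2r$. Hence $d(b_j,m_j)\to0$. Passing to the limit in $2d(m_j,x_j)\le d(a_j,x_j)+d(c_j,x_j)$ gives $C(+1,0)$.

(iv) Ptolemy's inequality is preserved by rescaling and by limits. For a reflected triple it reads $2d(b,x)\le d(a,x)+d(c,x)$, which is $C(+1,0)$.

In each case Theorem \ref{criterion} applies.
\end{proof}

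\begin{proof}[Proof of Theorem \ref{groups}]
(1) Again, one direction is Theorem \ref{KPT}. Let $E\subset G$ be $\alpha$-regular. The space $G$ is proper, and each pointed rescaling of it is isometric to $(G,e)$. So the tangents in Lemma \ref{tangent} embed isometrically in $G$. By Lemma \ref{horizontal}, they also embed isometrically in $(V_1,\|\cdot\|)$.

If this norm is strictly convex, the tangents satisfy $C(+1,0)$, and Theorem \ref{criterion} applies. The only remaining case is $\dim V_1=2$. Recall that $\alpha\ge1$. If $\alpha=1$, we use Theorem \ref{KPT}. If $\alpha>1$, Lemma \ref{plane} shows that $\alpha=2$ and that every tangent is isometric to $V_1$. Then $E$ is rectifiable by Theorem \ref{bate}.

(2) Let $Q=\sum_ss\dim V_s$, and normalize Haar measure so that balls of radius $r$ have measure $(2r)^Q$. If there were no set $S$ as in the statement, $G$ itself would be a $Q$-model. By Lemma \ref{horizontal}, $\pi$ would then be injective, which forces $G=V_1$.
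\end{proof}

Two natural cases are not covered. One is that of norms that are not strictly convex, in dimension at least three. There a reflection of $a$ through $b$ need not be $2b-a$, and the second difference in Lemma \ref{symmetry} can have either sign. The other is that of general Carnot--Carath\'eodory distances in step at least three, where lines need not be straight \cite{HL}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{99}

\bibitem{AKP} S.~Alexander, V.~Kapovitch and A.~Petrunin, \emph{Alexandrov Geometry: Foundations}, Graduate Studies in Mathematics 236, Amer. Math. Soc., 2024.

\bibitem{Bat} D.~Bate, Characterising rectifiable metric spaces using tangent spaces, \emph{Invent. Math.} 230 (2022), 995--1070.

\bibitem{Bes} A.~S.~Besicovitch, On the fundamental geometrical properties of linearly measurable plane sets of points II, \emph{Math. Ann.} 115 (1938), 296--329.

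\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{Fed} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Gig} N.~Gigli, The splitting theorem in non-smooth context, arXiv:1302.5555.

\bibitem{GMS} N.~Gigli, A.~Mondino and G.~Savar\'e, Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows, \emph{Proc. Lond. Math. Soc.} 111 (2015), 1071--1129.

\bibitem{Hak} E.~Hakavuori, Infinite geodesics and isometric embeddings in Carnot groups of step 2, \emph{SIAM J. Control Optim.} 58 (2020), 447--461.

\bibitem{HL} E.~Hakavuori and E.~Le Donne, Blowups and blowdowns of geodesics in Carnot groups, \emph{J. Differential Geom.} 123 (2023), 267--310.

\bibitem{HS} W.~Hebisch and A.~Sikora, A smooth subadditive homogeneous norm on a homogeneous group, \emph{Studia Math.} 96 (1990), 231--236.

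\bibitem{JM} A.~Julia and A.~Merlo, On sets with unit Hausdorff density in homogeneous groups, arXiv:2203.16471.

\bibitem{Kir} B.~Kirchheim, Rectifiable metric spaces: local structure and regularity of the Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 121 (1994), 113--123.

\bibitem{Li} S.~Li, The measure contraction property and rectifiability, arXiv:2610.39083.

\bibitem{MMR} M.~Magnabosco, A.~Mondino and T.~Rossi, On the rectifiability of $\mathrm{CD}(K,N)$ and $\mathrm{MCP}(K,N)$ spaces with unique tangents, arXiv:2505.01151.

\bibitem{Mar61} J.~M.~Marstrand, Hausdorff two-dimensional measure in 3-space, \emph{Proc. London Math. Soc.} (3) 11 (1961), 91--108.

\bibitem{Mar64} J.~M.~Marstrand, The $(\varphi,s)$ regular subsets of $n$-space, \emph{Trans. Amer. Math. Soc.} 113 (1964), 369--392.

\bibitem{Mat75} P.~Mattila, Hausdorff $m$ regular and rectifiable sets in $n$-space, \emph{Trans. Amer. Math. Soc.} 205 (1975), 263--274.

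\bibitem{Mat95} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{Mat23} P.~Mattila, \emph{Rectifiability: A Survey}, Cambridge University Press, 2023.

\bibitem{Pre} D.~Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities, \emph{Ann. of Math.} 125 (1987), 537--643.

\bibitem{PT} D.~Preiss and J.~Ti\v{s}er, On Besicovitch's $\frac12$-problem, \emph{J. London Math. Soc.} (2) 45 (1992), 279--287.

\bibitem{Rig} S.~Rigot, Isodiametric inequality in Carnot groups, \emph{Ann. Acad. Sci. Fenn. Math.} 36 (2011), 245--260.

\bibitem{Wil} B.~Wilson, Density properties of sets in finite-dimensional, strictly convex Banach spaces, arXiv:2310.10031.

\end{thebibliography}

\end{document}
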